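\documentclass[reqno,12pt]{article}
\usepackage{amssymb,amsthm,amsmath,amsfonts}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}
\DeclareMathOperator{\supp}{supp}
\def\I{\mathrm{i}}
\def\D{{\mathbb D}}
\def\C{{\mathbb C}}
\def\eps{\varepsilon}

\begin{document}

\title{On the limits of solutions of the Polubarinova-Galin equation
and the density of global solutions}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We characterize the L\"owner chains which are limits of classical solutions of the
Polubarinova-Galin equation in the ill-posed case of a receding fluid. They are exactly
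those which satisfy the corresponding differential inequality, and for a fluid blob
polynomial solutions suffice. Smooth chains satisfying the strict inequality can be
approximated on infinite time intervals, with initial data converging in $C^\infty$.
Consequently every smooth bubble or channel interface has arbitrarily small perturbations
whose evolution is smooth for all time, with a prescribed growth exponent or finger width.
In the channel we also prove that the global logarithmic solutions are dense.
\end{abstract}

\section{Introduction}

Exact solutions for a viscous fluid receding in a Hele-Shaw cell without surface tension
have a long history, see for example \cite{Saffman59}, \cite{SB84}, \cite{Howison86},
\cite{MD94}, \cite{DM94} and the book \cite{GV06}. If $f(\cdot,t)$ is the conformal map
from the unit disk onto the fluid region, and the origin corresponds to the sink, the motion
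is governed by the Polubarinova-Galin equation
\begin{equation}\label{pg}
-\re\left[\dot f(\zeta,t)\overline{\zeta f'(\zeta,t)}\right]=1
\quad\text{for }\zeta\in\partial\D .
\end{equation}
B.~Shraiman and D.~Bensimon \cite{SB84} proposed to understand the motion through the roots
of $f'$. For injection, which is (\ref{pg}) with time reversed, B.~Gustafsson and
Y.-L.~Lin \cite{GL13} showed that the roots of a global polynomial solution, and the poles
of a global rational one, escape to infinity in an orderly way. For a receding fluid the
problem is ill-posed, and a root may reach the unit circle and end the solution with a cusp.
Apart from a few special cases, polynomial solutions break down in finite time.
Two basic questions arise. Which motions can a classical solution perform?
How large is the set of initial data for which it never breaks down?

Partial answers are known. P.~Saffman \cite{Saffman59} and S.~Howison \cite{Howison86}
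found families of logarithmic solutions which exist for all time, and the latter used them
to show that a nearly flat interface can develop many different finger patterns.
E.~DiBenedetto and A.~Friedman \cite{DF84} constructed receding flows from a prescribed final
fluid region by means of an obstacle problem, and proved regularity under geometric
assumptions. M.~Mineev-Weinstein and S.~Dawson \cite{MD94}, \cite{DM94} put forward the
cusp-free logarithmic solutions as a description of general interfaces. This led to a debate
on whether (\ref{pg}) by itself selects the Saffman-Taylor finger of width $1/2$
\cite{Mineev98}, \cite{MC98}. Monotonicity is a natural tool when the interface is a graph
or is starlike (compare \cite{GPV04}). For a general interface we know of no earlier proof
that global solutions, logarithmic or not, start arbitrarily close to it.

The present paper answers both questions up to approximation. We treat a blob with a sink at
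the origin, a bubble with a sink at infinity, and a periodic channel. The maximum principle
shows that every solution of (\ref{pg}) satisfies
\begin{equation}\label{ineq}
-\re\left[\dot f(\zeta,t)\overline{\zeta f'(\zeta,t)}\right]\geq|\zeta|^2
\quad\text{for }0<|\zeta|<1 .
\end{equation}
For smooth maps (\ref{ineq}) just says that the interface recedes at least as fast as
Darcy's law requires. Our main result is that this is the only constraint. An absolutely
continuous family of conformal maps is a locally uniform limit of classical solutions of
(\ref{pg}) if and only if it satisfies (\ref{ineq}) (Theorem~\ref{thm:closure}). In
particular, if the time parametrization is disregarded, polynomial solutions are dense among
all L\"owner chains (Corollary~\ref{cor:loewner}).

A smooth chain satisfying the strict inequality can moreover be followed by a single
solution for all time, with any prescribed time dependent accuracy, and with initial data as
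close as we please in $C^\infty$ (Theorem~\ref{thm:global}). Hence global solutions are
dense for the bubble and the channel, and they remain dense when the long time behavior is
prescribed. The diameter of the bubble may grow like $t^\beta$ for any $\beta>1/2$, with any
smooth strictly starlike limit shape (Corollary~\ref{cor:bubble}). In the channel the limit
may be the finger of any width (Corollary~\ref{cor:finger}). Finally, every smooth interface
in the channel is a $C^\infty$ limit of initial data of global solutions of the form
\begin{equation}\label{log}
f(\zeta,t)=-\I\log\zeta+\I a(t)+\sum_{j=1}^{\ell}\alpha_j\log\Big(1-\frac{\zeta}{\zeta_j(t)}\Big),
\quad |\zeta_j(t)|>1,
\end{equation}
and the fraction of the channel which is displaced can be prescribed
(Theorem~\ref{thm:log}). For these solutions $f'$ is rational, and none of its roots ever
reaches the unit circle.

The solutions we construct gain speed by leaving a comb of thin fjords of fluid behind.
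We place line masses along the intended fjords and sweep them out by an obstacle problem.
The main difficulty is to show that no bubble is trapped and no cusp is formed at any time;
the general theory gives regularity only outside a small set of times \cite{FRS20}. We
prove that the obstacle solution differs from its homogenized limit by the square of the
spacing of the comb. On the scale of the comb this error is bounded, so Liouville's theorem
gives monotonicity along the fjords, and this excludes singular points.

Several of the underlying ideas are due to others. Reversing time in the obstacle problem is
the method of \cite{DF84}. Averaged models of fine fingering appear in \cite{LHOW90} and
\cite{Otto99}, and homogenization of Hele-Shaw flow through the obstacle problem in
\cite{KM09}. Our results have the form of an $h$-principle, as do those of \cite{Sz12},
\cite{CCF21} on mixing in porous media. Those papers construct weak solutions, whereas ours
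are classical and start from perturbed data.

Section~\ref{sec:prep} fixes the notations and recalls what we need about free boundaries.
Section~\ref{sec:weak} gives a criterion for a weak solution to be classical, and
Section~\ref{sec:comb} verifies it for combs. The approximation theorems are proved in
Section~\ref{sec:approx} and applied to global solutions in Section~\ref{sec:global}.

\section{Preparatory material}\label{sec:prep}

\subsection{List of notations}

\begin{itemize}
\item $\D$ is the unit disk, $\D^\times=\D\setminus\{0\}$, $B(z,r)$ is an open disk, $m$ is
area measure, and $\partial=\partial/\partial z$.

\item $\dot f=\partial f/\partial t$, $f'=\partial f/\partial\zeta$ and
$h^*(\zeta)=\overline{h(1/\bar\zeta)}$.

\item A \textbf{normalized map} is a univalent function on $\D$ with one of the expansions
\begin{align*}
f(\zeta)&=a\zeta+O(\zeta^2), && a>0 &&\text{(blob)},\\
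f(\zeta)&=a/\zeta+O(1), && a>0 &&\text{(bubble)},\\
f(\zeta)&=-\I\log\zeta+\I a+O(\zeta), && a\in\mathbb R &&\text{(channel)}.
\end{align*}
In the channel $f$ takes values in the cylinder $\C/2\pi\mathbb Z$, made into a sphere by
adding its two ends. The fluid region is $\Omega=f(\D)$ and the sink is $z_*=f(0)$.
Unless a geometry is named, all statements hold in all three.

\item A normalized map is \textbf{smooth} if it extends to an injective map of
$\overline\D$ which is finite and $C^\infty$, with $f'\neq0$, near $\partial\D$. It is
\textbf{polynomial} if it differs from its leading term by a polynomial. Taylor sections
approximate any smooth map by smooth polynomial ones.

\item $C^k$ norms are taken on $\partial\D$. Locally uniform convergence refers to compact
subsets of $\D^\times$, or of $\D^\times\times I$ for a time interval $I$. By
Carath\'eodory's theorem \cite{Pommerenke75} it corresponds to kernel convergence of the
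fluid regions.
\end{itemize}

\subsection{Basic equations}

For a family $F(\zeta,t)$, $t\in I$, of smooth maps which is jointly $C^\infty$ up to
$\partial\D$, set
$$
J(\theta,t)=-\re\left[\dot F\,\overline{\zeta F'}\right],\quad\zeta=e^{\I\theta}.
$$
We call $F$ a \textbf{chain} if $J>0$, a \textbf{strict chain} if $J>1$, and a
\textbf{solution} if $J=1$. We write $\Omega(t)=F(\D,t)$ and $\Gamma(t)=\partial\Omega(t)$.
For a chain the domains decrease, $(\theta,t)\mapsto F(e^{\I\theta},t)$ is a diffeomorphism
onto the region swept by $\Gamma(t)$, and there
\begin{equation}\label{jac}
dm=J\,d\theta\,dt .
\end{equation}
The Green's function $G_t=-\log|F^{-1}(\cdot,t)|$ is extended by zero outside $\Omega(t)$.
Away from the sink, $\Delta G_t$ is the measure $d\theta$ on $\Gamma(t)$.

Because of the normalization we have the L\"owner-Kufarev equation
\begin{equation}\label{lk}
\dot F=-\zeta F'P,
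\end{equation}
where $P$ is holomorphic in $\D$, $P(0,t)$ is real, and $\re P=J/|F'|^2$ on $\partial\D$.
The number $P(0,t)$ equals $-\dot a/a$, $\dot a/a$ and $\dot a$ in the three geometries.
Since $|F'|^{-2}$ is subharmonic, $J\geq1$ implies $\re P\geq|F'|^{-2}$ in $\D$, which is
(\ref{ineq}). For smooth polynomial initial data, (\ref{lk}) with $J=1$ reduces to a finite
system of ordinary differential equations, so a solution exists for a short time
\cite{SB84}, \cite{Gustafsson84}.

A family of normalized maps, not necessarily smooth, is \textbf{absolutely continuous} if
it is the time integral of a function $\dot F$ which is holomorphic in $\D^\times$ and has
locally integrable bounds on compact subsets of $\D^\times$. Such a family is a
\textbf{relaxed solution} if it satisfies (\ref{ineq}) for almost every $t$.

\subsection{The obstacle problem}

Let $u\geq0$ solve
\begin{equation}\label{obst}
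\Delta u=\chi_{\{u>0\}}
\end{equation}
in a plane domain. Then $u$ is locally $C^{1,1}$. The first three facts below are due to
L.~Caffarelli, see \cite{Caffarelli98} and \cite[Chapters 3 and 4]{PSU12}.

\begin{itemize}
\item[(O1)] If $x\in\overline{\{u>0\}}$ and (\ref{obst}) holds in $B(x,r)$, then
$\sup_{B(x,r)}u\geq r^2/4$.

\item[(O2)] At a point $x_0\in\partial\{u>0\}$ the functions $r^{-2}u(x_0+rx)$ converge in
$C^1_{\rm loc}$, along a sequence $r\to0$, either to $\frac12(x\cdot e)_+^2$ with $|e|=1$
or to a quadratic form. In the first case $x_0$ is called \textbf{regular}, and near $x_0$
the set $\{u>0\}$ is one side of a smooth arc. Otherwise $x_0$ is \textbf{singular}.

\item[(O3)] There are $\eta_0,c_0>0$ such that, if (\ref{obst}) holds and
$|u-\frac12(x\cdot e)_+^2|\leq\eta_0$ in $B(0,1)$, then in $B(0,c_0)$ we have
$\partial_eu\geq0$ and all free boundary points are regular.

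\item[(O4)] Every point of $\partial\{u>0\}$ lies on the boundary of an open disk contained
in $\{u>0\}$.
\end{itemize}

Statement (O4) follows from M.~Sakai's theorem \cite{Sakai91}, applied to the Schwarz
function $\bar z-4\partial u$. By that theorem the free boundary is locally a subset of an
analytic arc, or two tangent analytic arcs bounding two components of $\{u>0\}$, or a cusp
pointing into $\{u>0\}$.

\section{Weak solutions near a given chain}\label{sec:weak}

In this section and the next, $F$ is a fixed family of the following kind.

\begin{itemize}
\item[(H)] $F$ is a solution on $[0,t_0]$ and a strict chain on $[t_0,T]$, where
$0<t_0\leq T<\infty$. We fix $T'<T$ and put $I=[0,T']$. In the channel we also allow
$T=\infty$ and $I=[0,\infty)$, provided that for some $t_1>t_0$ and $0<\lambda<1$,
\begin{equation}\label{flat}
F(\zeta,t)=-\I\log\zeta+\I(c+t/\lambda)\quad\text{for }t\geq t_1 .
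\end{equation}
\end{itemize}

Note that $F$ is continuous, but $\dot F$ jumps at $t_0$. Let $W$ be a smooth Jordan domain
containing $\overline{\Omega(0)}$, with Green's function $G_W(z,w)$. Equations involving
$\Delta$ are understood in $W\setminus\{z_*\}$.

Let $\nu$ be the measure which equals $m$ on $\Omega(T)$ (this part is absent if
$T=\infty$), equals $(J-1)\,d\theta\,dt$ on the swept region, and vanishes elsewhere. It
represents the fluid which is never removed. By (\ref{jac}), $m-\nu$ has positive density
outside $\Omega(T)$, and the function $U_t=\int_t^TG_s\,ds$ satisfies
\begin{equation}\label{U}
\Delta U_t=(m-\nu)|_{\Omega(t)} .
\end{equation}
Consider a point of $\Omega(t)$ at a small distance $d$ from $\Gamma(t)$, and let $n$ be the
inner normal at the nearest point of $\Gamma(t)$. Only an $s$-interval of length comparable
to $d$ contributes to $U_t$, and on it $\nabla G_s$ has direction $n+O(d)$. Hence, uniformly
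for $t\in I$,
\begin{equation}\label{Uest}
cd^2\leq U_t\leq Cd^2,\quad|\nabla U_t|\leq Cd,\quad
\frac{\nabla U_t}{|\nabla U_t|}=n+O(d).
\end{equation}
Further inside, $U_t$ is bounded below by a positive constant. Outside $\Omega(t)$ it is zero.

Now let $\mu$ be a positive measure such that
\begin{equation}\label{phi}
\nu-\mu=\Delta\phi\quad\text{with $\phi$ bounded and continuous.}
\end{equation}
Call a lower semicontinuous function $u\geq0$ admissible for the time $t$ if
$\Delta u\leq m-\mu$ and $u-U_t$ is bounded below.

\begin{lemma}\label{lem:weak}
For $t\in I$ there is a least admissible function $u_t$, and the following hold.
\begin{itemize}
\item[(i)] $u_t$ is continuous, satisfies $\Delta u_t=m-\mu$ where it is positive, and
solves (\ref{obst}) outside $\supp\mu$.
\item[(ii)] $|u_t-U_t|\leq2\sup|\phi|$.
\item[(iii)] $0\leq u_t-u_s\leq(s-t)G_W(\cdot,z_*)$ for $t<s$.
\end{itemize}
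\end{lemma}

\begin{proof}
Let $\psi$ be a bounded solution of $\Delta\psi=(m-\nu)|_{W\setminus\Omega(t)}$ and put
$\Psi=U_t+\phi+\psi$, so that $\Delta\Psi=m-\mu$. Then $u$ is admissible if and only if
$u-\Psi$ is superharmonic, bounded below, and at least $-\Psi$. Such a function extends
superharmonically to $z_*$, where $-\Psi$ tends to $-\infty$. We thus have an ordinary
obstacle problem in $W$, which gives existence and (i).

The function $U_t+\phi+\sup|\phi|$ is admissible. On the other hand,
$u_t-\phi+\sup|\phi|-U_t$ is superharmonic and bounded below in $\Omega(t)$ and nonnegative
outside, hence nonnegative everywhere. This proves (ii). For (iii), note that $u_t$ is
admissible for $s$ and that $u_s+(s-t)G_W(\cdot,z_*)$ is admissible for $t$.
\end{proof}

Given a sequence of measures $\mu_n$, with potentials $\phi_n$ as in (\ref{phi}), we write
$u_{n,t}$ for the corresponding functions and $\Omega_n(t)=\{u_{n,t}>0\}\cup\{z_*\}$.

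\begin{lemma}\label{lem:classical}
Suppose that $\sup|\phi_n|\to0$ and that $K_n=\supp\mu_n\cup\{z_*\}$ is connected and lies
in an $o(1)$-neighborhood of $\overline{\Omega(t_0)}$. Suppose also that, for large $n$,
\begin{equation}\label{reg}
K_n\subset\Omega_n(t)\text{ and all free boundary points of }u_{n,t}\text{ are regular}
\quad(t\in I).
\end{equation}
Then for large $n$ there is a solution $f_n$ on $I$ with $f_n(\D,t)=\Omega_n(t)$. Moreover
$f_n\to F$ locally uniformly on $\D^\times\times I$, and with all derivatives on
$\partial\D\times[0,t']$ for every $t'<t_0$ in $I$. If $t_0=T$, then (\ref{reg}) holds
automatically.
\end{lemma}

\begin{proof}
We first consider $t\leq t'<t_0$. By Lemma~\ref{lem:weak}(ii), (O1) and minimality,
$\Omega_n(t)$ differs from $\Omega(t)$ only within distance $o(1)$ of $\Gamma(t)$. Near
$\Gamma(t)$ both $U_t$ and $u_{n,t}$ solve (\ref{obst}). On a fixed small scale $U_t$ is
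within $\eta_0/2$ of a half-plane solution, so (O3) applies to $u_{n,t}$ for large $n$.
This gives (\ref{reg}) for these $t$, and hence the last assertion. The monotonicity in (O3)
also shows that the complement of $\Omega_n(0)$ is connected.

Next fix a large $n$. We show that every $\Omega_n(t)$ is a Jordan domain. It is connected,
because $u_{n,t}$ would be subharmonic with zero boundary values in a component missing
$K_n$. By (\ref{reg}) its boundary consists of finitely many disjoint smooth curves.
Suppose that its complement has a component $E$ not containing $\partial W$. The complement
of $\Omega_n(0)$ is smaller and connected, so it misses $E$. By Lemma~\ref{lem:weak}(iii)
there is a least time $s>0$ at which $u_{n,s}$ has a zero in $E$. By (\ref{reg}), $u_{n,s}$
vanishes on a disk in $E$. By (O1) and continuity in time, $u_{n,s'}$ vanishes at the center
of this disk for $s'$ slightly less than $s$. This is a contradiction.

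Let $f_n(\cdot,t)$ be the normalized map onto $\Omega_n(t)$. The argument just used shows
that zeros of $u_{n,s}$ accumulate at every point of $\partial\Omega_n(t)$ as $s\to t$.
So $f_n$ is continuous in $t$ by the kernel theorem. To prove that $f_n\to F$, let
$s_n\to t$. Compact subsets of $\Omega(t)$ eventually lie in $\Omega_n(s_n)$. If a disk
centered on $\Gamma(t)$ were contained in $\Omega_n(s_n)$ for infinitely many $n$, we would
get $\Delta U_t=m-\nu$ in the whole disk, contrary to (\ref{U}). Thus
$f_n(\cdot,s_n)\to F(\cdot,t)$ locally uniformly.

We now derive the equation, dropping the index $n$ on $f$ and $u$. The function
\begin{equation}\label{schwarz}
S_t=\bar z-4\partial u_t
\end{equation}
is holomorphic in $\Omega_n(t)\setminus K_n$ and equals $\bar z$ on the boundary. If
$K_n\subset f(B(0,r),t)$, the formula
\begin{equation}\label{reflect}
f^*(\zeta,t)=S_t(f(\zeta,t)),\quad r<|\zeta|<1,
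\end{equation}
therefore continues $f$ holomorphically to $|\zeta|<1/r$. On compact time intervals $r$ can
be fixed, and interior gradient estimates for $u_t$ give uniform bounds for the
continuation. By Vitali's theorem it depends continuously on $t$. Since the boundary is a
smooth curve, $f'\neq0$ on $\partial\D$.

Let $\Phi_t=f^{-1}(\cdot,t)$ and $t<s$. The nonnegative function $u_t-u_s$ has a logarithmic
pole of strength $s-t$ at $z_*$. Away from the pole it is harmonic in $\Omega_n(s)$ and
subharmonic in $\Omega_n(t)$. Hence it lies between $s-t$ times the Green's functions of
these two domains. It follows that $\partial_tu_t=\log|\Phi_t|$ in $\Omega_n(t)$, and so
$\partial_tS_t=-2\Phi_t'/\Phi_t$. By analytic continuation the last identity holds in a
neighborhood of the boundary.

Put $\delta f=f(\cdot,s)-f(\cdot,t)$, with $s$ on either side of $t$. On $\partial\D$ we
have $\bar f=S_t(f)$ and $S_t'(f)=-\overline{\zeta f'}/(\zeta f')$. Subtracting the first of
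these relations at the times $s$ and $t$ gives
$$
\re\left[\delta f\,\overline{\zeta f'}\right]=-(s-t)(1+o(1))+O(|\delta f|^2).
$$
The function $\delta f/(\zeta f')$ is holomorphic in $\D$ and real at the origin, so its
$L^2$ norm is controlled by that of its real part. As $\delta f\to0$ uniformly, we conclude
that $\delta f/(s-t)$ converges and that (\ref{lk}) holds with $J=1$. The right member of
(\ref{lk}) is holomorphic in a fixed neighborhood of $\partial\D$, so $f$ is smooth in $t$.

Finally, for $t\leq t'<t_0$ the radius $r$ and the bounds in (\ref{reflect}) are independent
of $n$. By Vitali's theorem $f_n\to F$ uniformly near $\partial\D$, and (\ref{lk}) gives
convergence of the time derivatives.
\end{proof}

As a first application we record a stability property, compare \cite{Lin11}.

\begin{proposition}\label{prop:poly}
For the blob, a solution on $[0,T]$ is a limit of polynomial solutions on every shorter
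interval $[0,T']$, with convergence of all derivatives.
\end{proposition}

\begin{proof}
Take $t_0=T$. Let $p_n$ be the Taylor sections of $F(\cdot,T)$, let $D_n=p_n(\D)$, and let
$\mu_n=m|_{D_n}$. The Green's potentials of $\mu_n-\nu$ tend to zero uniformly, so
Lemma~\ref{lem:classical} applies. Inside $D_n$, modify (\ref{schwarz}) by replacing $\bar z$
with $p_n^*\circ p_n^{-1}$. The resulting function is continuous across $\partial D_n$, hence
meromorphic in $\Omega_n(t)$ with its only pole at the origin. By (\ref{reflect}),
$f_n(\cdot,t)$ is a polynomial.
\end{proof}

\section{Combs give classical solutions}\label{sec:comb}

Assume (H) with $t_0<T$. Let $N$ be a large integer, $\eps=2\pi/N$ and $\theta_j=j\eps$.
The curves
$$
t\mapsto F(e^{\I\theta_j},t),\quad t_0\leq t\leq T,\quad 1\leq j\leq N,
$$
will be called \textbf{teeth}. Let $\mu_N$ consist of $m|_{\Omega(T)}$ together with the
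measures $\eps(J(\theta_j,t)-1)\,dt$ on the teeth. Their densities with respect to arc
length lie between $c\eps$ and $C\eps$. Constants do not depend on $N$.

\begin{lemma}\label{lem:potential}
We have $\nu-\mu_N=\Delta\phi_N$ with $\phi_N$ continuous and $|\phi_N|\leq C\eps^2$.
\end{lemma}

\begin{proof}
For $T<\infty$ take $\phi_N(z)=\frac1{2\pi}\int G_W(z,w)\,d(\mu_N-\nu)(w)$. Only $w$ in the
compact ring swept by the teeth matter. If $z$ is away from the ring, $G_W$ is smooth in $w$.
Otherwise, smoothing the logarithm on the scale $\eps$ gives $G_W=G^1+G^2$, where $G^1$
vanishes for $|z-w|\geq\eps$ and is elsewhere at most $C\log(2\eps/|z-w|)$ in modulus, while
$G^2$ and its $w$-derivatives up to order three are $O((|z-w|+\eps)^{-3})$.

The integrals of $|G^1|$ against $\nu$ and $\mu_N$ are $O(\eps^2)$, since a bounded number of
teeth meet $B(z,\eps)$. For a smooth periodic function $h$, Fourier expansion gives
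$$
\Big|\eps\sum_jh(\theta_j)-\int_0^{2\pi}h\,d\theta\Big|\leq C\eps^3\int_0^{2\pi}|h'''|\,d\theta .
$$
Apply this to $h(\theta)=G^2(z,F(e^{\I\theta},t))(J(\theta,t)-1)$ and integrate in $t$. By
(\ref{jac}) the contribution of $G^2$ is at most
$C\eps^3\int(|z-w|+\eps)^{-3}\,dm(w)\leq C\eps^2$.

If $T=\infty$, we treat the part $t\leq t_1$ in this way. For the rest, write $z=x+\I y$ and
$y_1=c+t_1/\lambda$. Then $\mu_N-\nu=(1-\lambda)\sum_{k\neq0}e^{\I kNx}$ for $y>y_1$, and
this part has the potential
$$
(1-\lambda)\sum_{k\neq0}e^{\I kNx}\int_{y_1}^\infty\frac{e^{-|k|N|y-s|}}{2|k|N}\,ds=O(N^{-2}).
\qedhere
$$
\end{proof}

For later use we make the teeth polygonal. Replace each tooth, or its part $t\leq t_1$ if
$T=\infty$, by an inscribed polygon, and spread the mass of each arc uniformly over its
chord. For fixed $N$ the change in $\phi_N$ tends to zero uniformly with the mesh. We choose
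the mesh below $\eps^2$ and so small that Lemma~\ref{lem:potential} still holds, and keep the
name $\mu_N$.

By Lemma~\ref{lem:weak} we now have
\begin{equation}\label{key}
|u_{N,t}-U_t|\leq C\eps^2\quad(t\in I).
\end{equation}
In particular $u_{N,t}>0$ on $\overline{\Omega(T)}$. If $z$ lies on a tooth, possibly at its
tip, then $\mu_N(B(z,s))\geq c\eps s$ for $s\leq\eps$. Since $u_{N,t}\geq0$ and
$\Delta u_{N,t}\leq m-\mu_N$, the mean value formula gives
$u_{N,t}(z)\geq c\eps r/2\pi-r^2/4$ for $r\leq\eps$. Thus
\begin{equation}\label{positive}
u_{N,t}\geq c'\eps^2\quad\text{on the teeth,}
\end{equation}
and $\Delta u_{N,t}=\chi_{\{u_{N,t}>0\}}-\mu_N$ everywhere.

\begin{lemma}\label{lem:regular}
For all large $N$ and all $t\in I$, every free boundary point of $u_{N,t}$ is regular.
\end{lemma}

\begin{proof}
Suppose that, along a sequence $N\to\infty$, the function $u_{N,s_N}$ has a singular point
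$z_N$. By (\ref{key}) and (\ref{Uest}), $z_N$ lies outside $\Omega(s_N)$ or within $C\eps$
of $\Gamma(s_N)$. In particular it stays away from $\Omega(T)$. It also stays away from
$\partial W$, by the first paragraph of the proof of Lemma~\ref{lem:classical}. Put
$$
v_N(x)=\eps^{-2}u_{N,s_N}(z_N+\eps x),\quad V_N(x)=\eps^{-2}U_{s_N}(z_N+\eps x),
$$
and let $\hat\mu_N$ be the correspondingly rescaled measure. We pass to subsequences without
comment. If $T=\infty$ and $s_N$ or $z_N$ is unbounded, compactness comes from the
translation invariance in (\ref{flat}).

The measures $\hat\mu_N$ converge, and so do their supports. The limit $\hat\mu$ is either
zero, or a constant $\kappa$ times arc length on a periodic array of parallel lines or
half-lines. Their direction $e$ is the limit of $\dot F/|\dot F|$. The half-lines extend in
the direction $e$, from endpoints lying on a line transversal to $e$. By (\ref{jac}) the
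distance between neighbors is $\varrho=J/|\dot F|$, while $\kappa=(J-1)/|\dot F|$, both
evaluated in the limit. So
\begin{equation}\label{gap}
0<\kappa<\varrho .
\end{equation}

By (\ref{Uest}), $V_N$ converges locally uniformly to a function $V$. If the distance from
$z_N$ to $\Omega(s_N)$ is large compared with $\eps$, then $V\equiv0$. Otherwise $V$ is
nondecreasing and unbounded along every line whose direction points strictly into the fluid.
The direction $e$ does so, because $J>0$. If $\hat\mu=0$ and $V\not\equiv0$, we let $e$ be
the inner normal.

The $v_N$ are locally bounded by (\ref{key}). They are equicontinuous because
$\hat\mu_N(B(x,r))\leq Cr$ for $r\leq1$. So they converge locally uniformly to a function
$v\geq0$ on $\C$. By (\ref{positive}) it is positive on $\supp\hat\mu$, and
\begin{equation}\label{limit}
\Delta v=\chi_{\{v>0\}}-\hat\mu,\quad|v-V|\leq C\quad\text{in }\C .
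\end{equation}
By (O1) the origin is a free boundary point of $v$. It is enough to show that it is regular.
Indeed, (O2) and (O3) then show that it is regular for $v_N$ when $N$ is large.

We shall use the following comparison principle. Let $v_1,v_2\geq0$ be continuous solutions
of the equation in (\ref{limit}), with measures $\hat\mu_1\leq\hat\mu_2$. If $v_1-v_2$ is
bounded above and $v_1$ has a zero, then $v_1\leq v_2$. For $(v_1-v_2)_+$ is subharmonic and
bounded in the plane, hence constant, and it vanishes at that zero.

The case $V\equiv0$, $\hat\mu=0$ cannot occur, by (O1). If $V\equiv0$ and $\hat\mu$ lives on
full lines, comparison in both directions gives
$$
v(x)=\tfrac12\big(\tfrac\kappa2-\operatorname{dist}(x,\supp\hat\mu)\big)_+^2 .
$$
By (\ref{gap}) this function has only regular free boundary points.

In the remaining cases, $v$ is not equal to a positive constant on any line parallel to $e$.
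If $V\not\equiv0$, this is because $V$ is unbounded on such a line. If $V\equiv0$ and
$\hat\mu$ lives on half-lines, $v$ is a bounded solution of (\ref{obst}) in a half-plane.
By (O1) it vanishes deep inside that half-plane, where the line eventually goes.

For $h>0$ the translate $v(\cdot+he)$ solves the equation with a measure which is at least
$\hat\mu$. Also $v-v(\cdot+he)\leq2C$, since $V$ is nondecreasing in the direction $e$.
By comparison,
$$
w_h=v(\cdot+he)-v\geq0 .
$$
It follows that $w_h$ is superharmonic in $\{v>0\}$.

By (O4) there is a disk $B\subset\{v>0\}\setminus\supp\hat\mu$ with $0\in\partial B$. In $B$
the function $\partial_ev$ is harmonic and nonnegative. Suppose that it vanishes identically.
Then, for small $h$, $w_h$ vanishes on the whole component of $\{v>0\}$ containing $B$.
So $v$ is a positive constant on a line parallel to $e$, which we have excluded.

Thus $\partial_ev>0$ in $B$. By Hopf's lemma, $\partial_ev(x)\geq c|x|$ on the radius of $B$
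ending at the origin. A limit as in (O2) therefore has an $e$-derivative which is nonnegative
and not identically zero. No quadratic form has this property, so the origin is regular.
\end{proof}

The support of $\mu_N$, together with the sink, is connected. Combining
Lemmas~\ref{lem:classical}, \ref{lem:potential} and \ref{lem:regular} we obtain:

\begin{theorem}\label{thm:comb}
Assume (H) with $t_0<T$. For large $N$ the domains $\Omega_N(t)$ are the fluid regions of a
solution $f_N$ on $I$. As $N\to\infty$, $f_N\to F$ locally uniformly on
$\D^\times\times I$, and with all derivatives on $\partial\D\times[0,t']$ for every $t'<t_0$
in $I$.
\end{theorem}

\section{Every relaxed solution is a limit of solutions}\label{sec:approx}

\subsection{Approximation of strict chains}

To continue a solution beyond the end of its time interval we shall apply
Theorem~\ref{thm:comb} again. This is possible because a strict chain may move as fast as we
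like, and so can retract the existing fjords almost at once.

\begin{lemma}\label{lem:join}
\begin{itemize}
\item[(a)] If $h_1,h_2$ are smooth maps with $\overline{h_2(\D)}\subset h_1(\D)$, there is a
strict chain from $h_1$ to $h_2$ on any sufficiently short time interval.

\item[(b)] Two strict chains on adjacent closed intervals which agree at the common endpoint
can be made into one strict chain. The change is arbitrarily small and confined to an
arbitrarily small neighborhood of that time.

\item[(c)] Let $F$ be a strict chain on $[b,T)$, let $b\leq b_n\to b$, and let $h_n$ be smooth
maps converging locally uniformly to $F(\cdot,b)$. For large $n$ there are strict chains $F_n$
on $[b_n,T)$, starting from $h_n$, such that $F_n=F$ for $t\geq b+o(1)$, and $F_n-F\to0$ on
compact subsets of $\D^\times$ uniformly in $t$.
\end{itemize}
\end{lemma}

\begin{proof}
(a) The ring between the two boundaries is conformally an annulus. The images of the
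concentric circles form a smooth foliation of the closed ring. The normalized maps onto the
domains which they bound depend smoothly on the parameter and form a chain. Speeding up time
by a factor multiplies $J$ by the same factor.

(b) Let $F$ be the concatenation, $F_\delta$ its mollification in $t$, and $\chi(t)$ a cutoff
equal to one near the junction. Use $F+\chi(F_\delta-F)$. Since $J$ is linear in $\dot F$ and
$F'$ is continuous in $t$, the inequality $J>1$ persists for small $\delta$. So does
univalence on $\overline\D$.

(c) Choose $\delta_n\to0$ so slowly that $b_n<b+\delta_n$ and
$\overline{\Omega(b+\delta_n)}\subset h_n(\D)$. By (a), join $h_n$ to $F(\cdot,b+\delta_n)$
on an interval $[b_n,b_n']$ with $b_n'<b+\delta_n$. During $[b_n',b+\sqrt{\delta_n}]$, run at
constant speed through the part of $F$ between the times $b+\delta_n$ and
$b+\sqrt{\delta_n}$. The speed factor is at least $1-\sqrt{\delta_n}$, so this chain is
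strict for large $n$. Then continue with $F$, and remove the two corners by (b). All modified
domains lie between $h_n(\D)$ and $\Omega(b+2\sqrt{\delta_n})$, so the kernel theorem gives
the convergence.
\end{proof}

\begin{theorem}\label{thm:global}
Let $F$ be a strict chain on $[0,T)$, where $0<T\leq\infty$. Let $k\geq0$, and let
$r(t)\in(0,1)$ and $\eta(t)>0$ be continuous functions on $[0,T)$. Then there is a solution
$f$ of (\ref{pg}) on all of $[0,T)$ such that
$$
\|f(\cdot,0)-F(\cdot,0)\|_{C^k}<\eta(0)
$$
and
$$
|f(\zeta,t)-F(\zeta,t)|<\eta(t)\quad\text{for }|\zeta|=r(t),\ 0\leq t<T .
$$
\end{theorem}

\begin{proof}
Take smooth polynomial maps converging to $F(\cdot,0)$ in $C^\infty$, let each of them evolve
as a solution for a sufficiently short time, and apply Lemma~\ref{lem:join}(c). This gives a
family $F_0$ which is a solution on some interval $[0,b_0]$, is a strict chain on $[b_0,T)$,
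and satisfies the two inequalities with $\eta/2$ in place of $\eta$.

Put $b_{-1}=0$ and choose $b_0<b_1<b_2<\dots$ tending to $T$. Suppose that $F_j$ is a solution
on $[0,b_j]$ and a strict chain on $[b_j,T)$. Apply Theorem~\ref{thm:comb} to $F_j$ on
$[0,b_{j+2}]$, with $t_0=b_j$ and $T'=b_{j+1}$. Continue the resulting solutions beyond
$b_{j+1}$ by Lemma~\ref{lem:join}(c). We get families which are solutions on $[0,b_{j+1}]$,
are strict chains on $[b_{j+1},T)$, and agree with $F_j$ for $t\geq b_{j+2}$. They converge
to $F_j$ locally uniformly, and with all derivatives on $\partial\D\times[0,b_{j-1}]$.

Let $F_{j+1}$ be one of them, so far out in the sequence that
$$
|F_{j+1}-F_j|<2^{-j-2}\eta(t)\quad\text{for }|\zeta|=r(t),\ 0\leq t<T,
$$
and that $F_{j+1}-F_j$ has $C^{k+j+1}$ norm less than $\delta_j$ on
$\partial\D\times[0,b_{j-1}]$. Univalence on $\overline\D$ with nonvanishing derivative is an
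open condition in $C^1$. We may therefore choose $\delta_j<2^{-j-2}\eta(0)$ successively so
small that, for each $j$, the changes from step $j$ onwards together preserve this condition
on $[0,b_{j-1}]$. Then the $F_j$ converge with all derivatives on compact time intervals to a
family of smooth maps with $J=1$. It satisfies both inequalities.
\end{proof}

\subsection{The closure of the set of solutions}

\begin{theorem}\label{thm:closure}
For an absolutely continuous family $F$ of normalized maps on $[0,T)$ the following are
equivalent.
\begin{itemize}
\item[(i)] $F$ satisfies (\ref{ineq}) for almost every $t$.
\item[(ii)] On every interval $[0,T']$ with $T'<T$, $F$ is a locally uniform limit of
solutions of (\ref{pg}).
\end{itemize}
For the blob, the solutions in (ii) can be taken to be polynomial.
\end{theorem}

\begin{proof}
Assume that solutions $f_n$ converge to $F$, and fix $\zeta\in\D^\times$. The functions $P_n$
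in (\ref{lk}) have positive real part, so $|P_n(\zeta,t)|\leq C_\zeta P_n(0,t)$. The integrals
$\int P_n(0,t)\,dt$ are increments of $a_n$ or $\log a_n$, and hence are bounded. Thus the
measures $\dot f_n(\zeta,t)\,dt$ are bounded, and they converge weakly to
$\dot F(\zeta,t)\,dt$ on $(0,T')$. Since $f_n'(\zeta,\cdot)\to F'(\zeta,\cdot)$ uniformly,
(\ref{ineq}) passes to the limit for almost every $t$. Using a countable dense set of points
$\zeta$ we get (i).

Conversely, assume (i) and fix $T'<T''<T$. For $r$ slightly less than one,
$F^r(\zeta,t)=F(r\zeta,t/r^3)$ is a family of smooth maps on a neighborhood of $[0,T'']$ in
$[0,T)$. By (\ref{ineq}) its function $J^r$ satisfies $J^r\geq1/r$ for almost every $t$.
Harnack's inequality, applied to $P$ in (\ref{lk}), gives $|\dot F^r|\leq C_rJ^r$ on
$\partial\D$.

Mollify $F^r$ in time, using a kernel of width $\delta$ which looks forward. Since $(F^r)'$ is
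continuous in $t$, the mollified family consists of smooth maps, and its $J$ is $1+o(1)$ times
the mollification of $J^r$ as $\delta\to0$. So it is a strict chain on $[0,T'')$ for small
$\delta$. Such chains approximate $F$, and Theorem~\ref{thm:global} gives (ii). The last
assertion follows from Proposition~\ref{prop:poly}.
\end{proof}

\begin{corollary}\label{cor:loewner}
Let $F(\zeta,s)=e^{-s}\zeta+\dots$, $0\leq s<S$, be any family of univalent functions with
decreasing images, and let $S'<S$. Then there are polynomial solutions $f_n$ and constants
$c_n>0$ such that $f_n(\zeta,c_ns)\to F(\zeta,s)$ locally uniformly on $\D\times[0,S']$.
\end{corollary}

\begin{proof}
By L\"owner theory \cite[Chapter 6]{Pommerenke75}, $F$ is absolutely continuous and satisfies
(\ref{lk}) with $\re P>0$ and $P(0,s)=1$. Fix $r<1$ and $S'<S''<S$. By Harnack's inequality,
$F(r\zeta,t/c)$ is a relaxed solution on $[0,cS'')$ if $c$ is small. Apply
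Theorem~\ref{thm:closure} and let $r\to1$.
\end{proof}

\begin{example}
Let $f_0$ be a smooth blob whose boundary has distance $R$ from the sink. A strict chain can
first shrink it to a disk of radius almost $R$, and then shrink the disk with $J$ slightly
larger than one. So for every $T<R^2/2$ there are polynomial solutions on $[0,T]$ with initial
data arbitrarily close to $f_0$ in $C^\infty$. On the other hand, letting $\zeta\to0$ in
(\ref{ineq}) gives $a(t)^2\leq a(0)^2-2t$, an inequality of O.~Kuznetsova (see
\cite[Section~4]{GL13}). By Koebe's theorem $a(0)\leq4R$. Thus the longest lifetime available
arbitrarily near $f_0$ lies between $R^2/2$ and $8R^2$, however close the roots of $f_0'$ are
to the unit circle.
\end{example}

\section{Global solutions}\label{sec:global}

We say that a set of solutions is \textbf{dense} if every smooth normalized map is a limit,
in $C^\infty$, of their initial data.

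\subsection{Prescribed long time behavior}

\begin{corollary}\label{cor:bubble}
For the bubble, each of the following sets of solutions on $[0,\infty)$ is dense.
\begin{itemize}
\item[(i)] Those with $t^{-\beta}f(\cdot,t)\to\varphi$ locally uniformly as $t\to\infty$.
Here $\beta>1/2$ is any given number, and $\varphi$ is any given smooth map which is strictly
starlike, that is, $\re[\varphi\overline{\zeta\varphi'}]<0$ on $\partial\D$.

\item[(ii)] Those for which $f(\cdot,t)/a(t)$ accumulates, as $t\to\infty$, at every
normalized map with $a=1$ which omits the origin.
\end{itemize}
\end{corollary}

\begin{proof}
(i) If $c$ is large, $(t+c)^\beta\varphi$ is a strict chain on $[0,\infty)$ whose first bubble
contains the given one in its interior. Join the given map to it by
Lemma~\ref{lem:join}(a), (b). Then apply Theorem~\ref{thm:global} with $r(t)\to1$ and
$\eta(t)\to0$.

(ii) Choose smooth maps $\varphi_j$ with $a=1$, each omitting a neighborhood of the origin,
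which accumulate at all the maps in question. If $R_j\to\infty$ fast enough,
Lemma~\ref{lem:join} gives a strict chain which starts from the given map and passes
arbitrarily near each $R_j\varphi_j$ in turn. Between two visits we let it spend a unit of
time as a growing circle, so that it is defined on $[0,\infty)$. Apply
Theorem~\ref{thm:global} as before.
\end{proof}

The area of the bubble is $2\pi t$ plus a constant. In (i) it is therefore comparable to the
diameter raised to the power $1/\beta$. So every mass dimension between $0$ and $2$ occurs on
a dense set of global solutions.

\begin{corollary}\label{cor:finger}
Let $0<\lambda<1$. In the channel, the solutions on $[0,\infty)$ for which
$$
f(\zeta,t)-\I t/\lambda\to-\I\log\zeta+2\I(1-\lambda)\log(1+\zeta)+{\rm const}
$$
locally uniformly as $t\to\infty$ are dense. The limit is the Saffman-Taylor finger of
relative width $\lambda$.
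\end{corollary}

\begin{proof}
Saffman's solution \cite{Saffman59} has the form
$-\I\log\zeta+\I a(t)+2\I(1-\lambda)\log(1+b(t)\zeta)$, where $0<b(t)<1$, $b(t)\to1$, and
$a(t)-t/\lambda$ converges. Replacing $t$ by $t+1-e^{-t}$ makes it a strict chain. Translate
it upwards into the given fluid region, and argue as in Corollary~\ref{cor:bubble}(i).
\end{proof}

\subsection{Logarithmic solutions}

The solutions just obtained involve infinitely many combs. In the channel one comb is enough
for global existence, and it gives a rational derivative.

\begin{theorem}\label{thm:log}
Let $0<\lambda<1$. In the channel, the solutions on $[0,\infty)$ which have the form
(\ref{log}), with constant coefficients $\alpha_j$, and satisfy $a(t)=t/\lambda+O(1)$ are
dense.
\end{theorem}

\begin{proof}
Approximate the given map by a smooth polynomial one and let this evolve for a short time
$t_0$. By Lemma~\ref{lem:join}(a), (b), continue it by a strict chain which eventually has the
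form (\ref{flat}). Then (H) holds with $T=\infty$. Theorem~\ref{thm:comb} gives solutions
$f=f_N$ on $[0,\infty)$ whose initial data converge in $C^\infty$ to the polynomial map.
Fix a large $N$.

The function (\ref{schwarz}) satisfies $\bar\partial S_t=\mu_N$ in
$\Omega_N(t)\setminus\{z_*\}$. The measure $\mu_N$ consists of finitely many segments and
vertical half-lines, each with constant density. The Cauchy transform of such a piece is a
constant times the logarithm of a linear or linear fractional function. Hence $S_t'$, defined
off the teeth, extends meromorphically across them. It has at most simple poles at the
vertices, with residues independent of $t$.

Far up in the channel, $u_{N,t}$ is the sum of a quadratic polynomial in $y$, a periodic
piecewise quadratic function of $x$, and a periodic harmonic function of at most quadratic
growth. So $S_t'$ is bounded there, and is holomorphic at the sink as a function of
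$e^{\I z}$.

Differentiating (\ref{reflect}) gives $-\zeta^{-2}(f')^*=S_t'(f)f'$. Thus $\zeta f'$ is
rational and finite at infinity. Its poles $\zeta_j(t)$ are simple, and are the reflections in
$\partial\D$ of preimages of vertices. The residues of $f'$ there are, up to sign, the
conjugates of the residues of $S_t'$. This is (\ref{log}).

Finally, let $y(t)=c+t/\lambda$ with $t$ large, so that $U_t=\frac\lambda2(y-y(t))_+^2$. By
(\ref{key}), $\Omega_N(t)$ contains the set $y>y(t)+1$. It does not contain the strip
$y(t)-1<y<y(t)$. Otherwise the horizontal mean of $u_{N,t}$ would have second derivative
$\lambda$ on an interval of length one while lying between $0$ and $C\eps^2$. Koebe's theorem
and the Schwarz lemma, applied to $e^{\I f}=e^{-a}\zeta+\dots$, now give $a(t)=y(t)+O(1)$.
\end{proof}

\begin{remark}
Away from the initial time our approximations are locally uniform in $\D$, not uniform up to
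the circle with derivatives. This cannot be avoided, since convergence in $C^1$ up to the
circle would force $J=1$. In particular, the finger in Corollary~\ref{cor:finger} may contain
thin threads of fluid, and the solutions in Theorem~\ref{thm:log} have many fjords, of total
relative width $1-\lambda$. We have not proved that logarithmic solutions are dense for the
bubble, nor that those converging to a single finger are dense in the channel.
\end{remark}

\end{document}
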